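\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title{On the scrambling time of Yang--Mills matrix quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}
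\subjclass{Primary 81Q50, 81T32; Secondary 81Q20, 60B20}
\keywords{Matrix quantum mechanics, fast scrambling, large $N$ limit, truncated evolutions}

\begin{abstract}
We prove the lower bound in the fast scrambling conjecture of Sekino and
Susskind for the massless bosonic BFSS matrix model, with scrambling measured
by squared commutators. At every inverse temperature $\beta$ and 't Hooft
coupling $\lambda$, with or without the singlet constraint, the scrambling
time is at least $c\min(\beta,\lambda^{-1/3})\log N-O(1)$. Here $N$ is the
size of the matrices and $c$ depends only on their number. Earlier operator
growth bounds were for substitutes of this model with bounded interaction
terms. The proof carries over to the large $N$ limit the truncation scheme by
which Driver and Tong extended Hepp's classical limit to unbounded
observables. To justify the truncation we show that, in spite of the flat
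directions of the potential, the thermal matrices have operator norms bounded
independently of $N$ outside an event of probability $O(e^{-N})$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec.1}

A perturbation of one degree of freedom of a chaotic quantum system is
expected to spread eventually over all $n$ of them. Prompted by the work of
Hayden and Preskill \cite{HP} on black holes, Sekino and Susskind \cite{SS}
conjectured that for few-body interactions at inverse temperature $\beta$ the
time needed for this obeys
\begin{equation}\label{e.conj}
t_{\ast}/\beta\geq C(\beta)\log n.
\end{equation}
Their main example is the matrix model of Banks, Fischler, Shenker and
Susskind \cite{BFSS}, and the Lagrangian which they display is its bosonic
part. Bounds of Lieb--Robinson type have since confirmed Eq.~(\ref{e.conj})
for a number of systems of spins and fermions, see
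\cite{LSHOH,Lucas,LO,YL}. These bounds do not apply to the matrix model
itself, because its quartic interaction is unbounded. Moreover, the interaction
vanishes on a non-compact set, so it is not clear at the outset that the
matrices even have the size suggested by 't Hooft's scaling.

The purpose of this paper is to prove Eq.~(\ref{e.conj}) for the bosonic
model. The large $N$ limit has long been viewed as a classical limit, see Yaffe
\cite{Yaffe}, and our strategy comes from the treatment of unbounded
observables in Hepp's classical limit \cite{Hepp} by Driver and Tong
\cite{DT}, who were in turn motivated by Rodnianski and Schlein \cite{RS}. That
strategy has three steps. One proves good estimates for a truncated evolution.
One shows that the truncated and true evolutions agree to all orders in the
small parameter. One then pays for the unbounded operators with a crude energy
bound, which loses only a fixed power of that parameter. We begin by describing
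the model.

\subsection{Basic Setup}\label{sec.1.1}

Fix $D\geq2$. [The case in \cite{BFSS,SS} is $D=9$.] For $N\geq2$ let $\h$ be
the space of traceless Hermitian $N\times N$ matrices, with inner product
$\Tr(AB)$ and orthonormal basis $\{e_a\}$. We write $|A|$ for the
Hilbert--Schmidt norm of a matrix and $\|A\|$ for its operator norm. A point
$X=(X_1,\dots,X_D)\in\h^D$ has
\[
n:=D(N^2-1)
\]
coordinates $x_\alpha=\Tr(e_aX_i)$, where $\alpha=(i,a)$. Let
$\cS\subset L^2(\h^D)$ be Schwartz space, and let $\tr$ denote the trace of
operators on $L^2(\h^D)$.

\begin{definition}[The Hamiltonian]\label{def.H}
The \textbf{Yang--Mills matrix Hamiltonian} is the self-adjoint closure of
\begin{equation}\label{e.H}
H:=-\frac{1}{2N}\Delta+NV(X)\text{ on }\cS,\quad\text{where}\quad
V(X):=\frac12\sum_{i<j}\big|[X_i,X_j]\big|^2 .
\end{equation}
For an operator $B$ we put $B(t):=e^{itH}Be^{-itH}$. The \textbf{canonical
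variables} are $q_\alpha:=\sqrt N x_\alpha$ and
$p_\alpha:=-iN^{-1/2}\partial_\alpha$, so that
$[q_\alpha,p_\gamma]=i\delta_{\alpha\gamma}$.
\end{definition}

We have chosen units in which the 't Hooft coupling is one. [It is restored in
Section \ref{sec.9}.] The group $SU(N)$ acts by
$(U(g)\psi)(X)=\psi(g^{-1}Xg)$, and this action commutes with $H$.

\begin{definition}[Gibbs states]\label{def.rho}
Let $\nu$ be either normalized Haar measure on $SU(N)$ (the \textbf{gauged}
model) or the point mass at the identity (the \textbf{ungauged} model). For
$0<\beta<\infty$ set
\[
\Pi:=\int U(g)\,d\nu(g),\qquad Z:=\tr\big(\Pi e^{-\beta H}\big),\qquad
\rho:=Z^{-1}\Pi e^{-\beta H}.
\]
\end{definition}

Thus $\Pi$ is either the projection onto the singlets or the identity. All of
our results hold in both cases. We will see in Section \ref{sec.3} that
$Z<\infty$, that the eigenfunctions of $H$ lie in $\cS$, and that
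$e^{-itH}\cS=\cS$. So all of the expressions below are well defined.

\begin{notation}\label{not.norm}
For an operator $B$ on $\cS$, and for an $N\times N$ matrix $Y=(Y_{cd})$ of
such operators, let
\[
\|B\|_\rho:=\|B\rho^{1/2}\|_{HS}\quad\text{and}\quad
\|Y\|_\rho^2:=\frac1N\sum_{c,d}\|Y_{cd}\|_\rho^2 .
\]
The commutator $[Y,B]$ and the evolution $Y(t)$ are taken entry by entry.
Observe that $\|Y\|_\rho$ is at most the operator norm of $Y$ on
$\C^N\otimes L^2(\h^D)$.
\end{notation}

\begin{definition}[Scrambling time]\label{def.t}
Let
\begin{equation}\label{e.C}
\mathcal C(t):=\frac1{n^2}\sum_{\alpha,\gamma}\big\|[q_\alpha(t),q_\gamma]\big\|_\rho^2
\quad\text{and}\quad
\sigma^2:=\frac1n\sum_\alpha\|q_\alpha\|_\rho^2 .
\end{equation}
The \textbf{scrambling time} at threshold $\theta>0$ is
$t_\ast(\theta):=\inf\{t\geq0:\mathcal C(t)\geq\theta\sigma^4\}$.
\end{definition}

This is the usual out-of-time-order diagnostic for matrix theories, compare
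\cite{Stanford,LO}. Because of the sums over $\alpha$ and $\gamma$,
$\mathcal C(t)$ is the expectation of a gauge invariant operator. In a
scrambled system it is expected to be close to $2\sigma^4$.

\subsection{Main results}\label{sec.1.2}

Our results are Theorem \ref{the.main}, its three corollaries, and the
equilibrium estimate in Theorem \ref{the.conf}. [The last is proved in Section
\ref{sec.4} and the others in Section \ref{sec.8}.]

\begin{definition}[Words]\label{def.word}
A \textbf{word} of length $m$ is a matrix valued function
\[
W(X)=A_0X_{i_1}A_1\cdots X_{i_m}A_m,
\]
where the $A_j$ are constant complex matrices with $\|A_j\|\leq1$. We regard
$W$ as a matrix of multiplication operators.
\end{definition}

\begin{theorem}\label{the.main}
There is a constant $\kappa$, depending only on $D$, such that the following
holds with
\begin{equation}\label{e.v}
v:=\kappa\max(1,\beta^{-1}).
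\end{equation}
For $k,m\in\mathbb N$ there exists $C=C(D,\beta,k,m)<\infty$ such that, for all
$N\geq2$, all words $W_0,\dots,W_k$ of length at most $m$, and all times
$t_0,\dots,t_k$ lying in an interval of length $\tau$,
\begin{equation}\label{e.main}
\Big\|\big[\cdots\big[W_0(t_0),\Tr W_1(t_1)\big],\dots,\Tr W_k(t_k)\big]\Big\|_\rho
\leq C\Big(\frac{e^{v\tau}}{N}\Big)^{k}.
\end{equation}
\end{theorem}

\begin{corollary}[Operator growth]\label{cor.size}
Let $z_1,\dots,z_{2n}$ be a list of the variables $q_\alpha$ and $p_\alpha$.
There exists $C=C(D,\beta)$ such that
\begin{equation}\label{e.size}
\frac1{2n}\sum_{a,b=1}^{2n}\big\|[z_a(t),z_b]\big\|_\rho^2\leq Ce^{2v|t|}
\quad\text{for all }N\geq2\text{ and }t\in\R.
\end{equation}
\end{corollary}

The left side of Eq.~(\ref{e.size}) measures the mean number of variables on
which $z_a(t)$ depends. It equals one at $t=0$, so the power of $N$ in this
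bound is optimal.

\begin{corollary}[The fast scrambling bound]\label{cor.fast}
The numbers $\sigma$ and $\sigma^{-1}$ are bounded uniformly in $N$, and
$\mathcal C(t)\leq Cn^{-1}e^{2v|t|}$. Consequently,
\begin{equation}\label{e.fast}
t_\ast(\theta)\geq\frac{\min(\beta,1)}{2\kappa}\log n-C(D,\beta,\theta).
\end{equation}
Further, let $\psi$ be any random unit vector whose mean density matrix is
$\rho$, and define $\mathcal C_\psi$ as in Eq.~(\ref{e.C}) with the pure state
$\psi$ in place of $\rho$. Then for $0<\delta<1$, with probability at least
$1-\delta$,
\begin{equation}\label{e.pure}
\mathcal C_\psi(t)\leq\frac{C(D,\beta)}{\delta n}\,e^{3v|t|}\quad\text{for all }t\in\R.
\end{equation}
\end{corollary}

In the planar limit one expects single trace operators to be generalized free
fields, so that their commutators are central. The case $k=2$ of the next
corollary shows that double commutators do remain small up to a time of order
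$\log N$.

\begin{corollary}[Single trace operators]\label{cor.trace}
In the setting of Theorem \ref{the.main}, with $O_j:=\Tr W_j$,
\[
\big\|[\cdots[O_0(t_0),O_1(t_1)],\dots,O_k(t_k)]\big\|_\rho\leq CN^{1-k}e^{kv\tau}.
\]
\end{corollary}

The rate $v$ is a constant multiple of the radius $R$ in the following theorem.

\begin{theorem}[Confinement]\label{the.conf}
There are constants $R_D\geq1$ and $C_D$, depending only on $D$, such that if
$R:=R_D\max(1,\beta^{-1})$ and $E$ is the indicator function of the set
$\{\max_i\|X_i\|>R\}$, then
\begin{equation}\label{e.conf}
\tr(E\rho)\leq C_D\max(1,\beta)\,e^{-N}\quad\text{for all }N\geq2\text{ and }\beta>0.
\end{equation}
\end{theorem}

\begin{remark}\label{rem.scope}
We do not address the other assertions of \cite{SS}, in particular that the
matrix model attains the bound (\ref{e.conj}). Nor do we treat the entropic
notion of scrambling which is described there. The constant $\kappa$ is not
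sharp, and for $D=9$ classical simulations \cite{GHS} suggest that the true
rate grows only like $\beta^{-1/4}$ as $\beta\downarrow0$. Finally, the
supersymmetric model is not covered. It has no Gibbs state without an infrared
regulator, and our proof of Theorem \ref{the.conf} uses the positivity of the
bosonic path integral.
\end{remark}

\subsection{Comparison with earlier work}\label{sec.1.3}

Lashkari, Stanford, Hastings, Osborne and Hayden \cite{LSHOH} proved a
logarithmic bound for certain four-body Hamiltonians patterned on
Eq.~(\ref{e.H}), and noted that their norm assumptions exclude the matrix
model. The closest result to ours is due to Lucas and Osborne \cite{LO}. They
obtained the analogue of Eq.~(\ref{e.size}), up to times of order $\log N$, for
a matrix of Majorana fermions at infinite temperature. They left both bosonic
matrices and finite temperature open. Corollary \ref{cor.size} has both
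features and needs no weak coupling assumption.

Maldacena, Shenker and Stanford \cite{MSS} derived the better growth rate
$2\pi/\beta$ for thermally regularized correlators, under a factorization
hypothesis. Ma, Li and Deng \cite{MLD} have recently obtained scrambling bounds
with the coefficient $\beta/2\pi$ from static estimates. We know of no proof of
the factorization hypothesis for Eq.~(\ref{e.H}). We do not use it, and our
commutators carry no regularization.

That zero point energy closes the flat directions at fixed $N$ is due to Simon
\cite{Simon} and L\"uscher \cite{Luscher}. The mass generation which underlies
Theorem \ref{the.conf} is predicted by the formal $1/D$ expansion, see
\cite{MMM}. Guionnet and Maurel-Segala \cite{GMS} proved operator norm bounds,
uniform in $N$, for matrix integrals with confining potentials. We are not
aware of an earlier such bound for the massless quantum model.

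Our use of the scheme of \cite{DT} differs from the original in two ways.
First, the cutoff there is on the number operator. Here such a cutoff would
only give $\|X_i\|=O(\sqrt N)$ and a growth rate of the same size, so we cut
off the spectrum of each matrix instead. Second, in \cite{DT} the truncated
evolution is shown to avoid the cutoff. Here we show this for the true
evolution by using the invariance of $\rho$, in the spirit of Lanford's
construction of equilibrium dynamics \cite{Lanford}.

\section{Background and Setup}\label{sec.2}

Throughout, $C$, $c$ and $r$ denote positive constants which do not depend on
$N$, on the times, or on the matrices $A_j$ in a word. In Sections
\ref{sec.2} and \ref{sec.4} they depend only on $D$. Elsewhere they may also
depend on $\beta$ and on the degrees and orders involved. We write
$O(N^{-\infty})$ for a quantity which is $O(N^{-j})$ for every $j$, with the
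same uniformity.

\subsection{Equations of motion}\label{sec.2.1}

On $\C^N\otimes\cS$ consider the matrices of operators
\[
X_i=N^{-1/2}\sum_ae_a\otimes q_{ia}\quad\text{and}\quad
P_i:=N^{-1/2}\sum_ae_a\otimes p_{ia}.
\]
For a scalar function $b$ let $\nabla_ib:=\sum_ae_a\partial_{ia}b$. Then
\begin{equation}\label{e.Pb}
[P_i,b]=-\frac iN\nabla_ib,
\end{equation}
and Heisenberg's equations take the form
\begin{equation}\label{e.eom}
i[H,X_i]=P_i,\qquad i[H,P_i]=-\nabla_iV=-\sum_j[X_j,[X_j,X_i]].
\end{equation}
Notice that $N$ does not appear in Eq.~(\ref{e.eom}). We will also use that, if
$B\in\h$ has eigenvalues $b_c$ and $\ad B:=[B,\cdot\,]$, then
\begin{equation}\label{e.cas}
\|\ad B\|_{HS}^2=\sum_a\big|[e_a,B]\big|^2=\sum_{c,d}(b_c-b_d)^2=2N|B|^2.
\end{equation}

\subsection{Gaussian estimates}\label{sec.2.2}

We need three standard facts, for which see \cite{Bogachev,AT,Vershynin}
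respectively.

\begin{itemize}
\item[(G1)] Suppose a centered Gaussian measure on a separable Banach space
has squared Cameron--Martin norm $Q$. Then a continuous linear functional $l$
has variance $\sup_Bl(B)^2/Q(B)$. If $Q'\geq0$ is a continuous quadratic form,
then weighting the measure by $e^{-Q'/2}$ and normalizing gives the centered
Gaussian measure associated to $Q+Q'$.

\item[(G2)] Let $\eta_s$ be a continuous centered Gaussian process on an
interval of length at most one, with $\E(\eta_s-\eta_{s'})^2\leq|s-s'|$ and
$\E\eta_s^2\leq b$. Then $\PP(\sup|\eta_s|>1+y)\leq2e^{-y^2/2b}$ for $y>0$.
[The Sudakov--Fernique comparison with Brownian motion gives
$\E\sup\eta_s\leq1$, and one then applies the Borell--TIS inequality.]

\item[(G3)] There is a set of at most $81^N$ unit vectors $u\in\C^N$ such that
$\|A\|\leq2\max_u|\langle u,Au\rangle|$ for every Hermitian matrix $A$.
\end{itemize}

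A \textbf{GUE matrix} is a centered Gaussian Hermitian matrix $G$ such that
$\E(\Tr AG)^2=|A|^2/N$ for Hermitian $A$. By (G3),
$\PP(\|G\|>y)\leq2\cdot81^Ne^{-Ny^2/8}$, and hence
\begin{equation}\label{e.gue}
\E\|G\|^{4N}\leq C^N .
\end{equation}
The next lemma is an estimate of quantum expander type. The use of positive
Wick weights in its proof is borrowed from \cite{HT,Pisier}.

\begin{lemma}\label{lem.exp}
Let $\zeta=(\zeta_1,\dots,\zeta_K)$ be a centered Gaussian vector in $\h^K$ such
that
\begin{equation}\label{e.covup}
\E\Big(\sum_k\Tr b_k\zeta_k\Big)^2\leq\frac hN\sum_k|b_k|^2
\quad\text{for all }b_1,\dots,b_K\in\h .
\end{equation}
Let $\mathcal L(\zeta):=\sum_k(\ad\zeta_k)^2$, acting on matrices with the
Hilbert--Schmidt norm. Then
\[
\E\big\|\mathcal L(\zeta)-\E\mathcal L(\zeta)\big\|^{2N}\leq(Ch^2K)^N .
\]
\end{lemma}

\begin{proof}
Let $\zeta'$ be an independent copy of $\zeta$. Then
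$\eta:=(\zeta+\zeta')/\sqrt2$ and $\eta':=(\zeta-\zeta')/\sqrt2$ are also
independent copies of $\zeta$, and
\[
\mathcal L(\zeta)-\mathcal L(\zeta')
=\sum_k\big(\ad\eta_k\ad\eta_k'+\ad\eta_k'\ad\eta_k\big).
\]
Let $G_k,G_k'$ be independent GUE matrices. By Eq.~(\ref{e.covup}), we obtain
the law of $(\sqrt hG_k)_k$ by adding an independent centered Gaussian vector
to $\eta$, and likewise for $\eta'$. So Jensen's inequality gives
\[
\E\|\mathcal L(\zeta)-\E\mathcal L(\zeta)\|^{2N}
\leq\E\|\mathcal L(\zeta)-\mathcal L(\zeta')\|^{2N}
\leq(2h)^{2N}\,\E\Big\|\sum_k\ad G_k\ad G_k'\Big\|^{2N}.
\]
Now $\ad G=G\otimes I-I\otimes G^{\mathsf T}$ and $G^{\mathsf T}$ is again a GUE
matrix. It therefore suffices to bound $Y_1:=\sum_kG_k\otimes G_k'$ and
$Y_2:=\sum_kG_kG_k'$.

By Wick's formula, the expected trace of a product of GUE matrices drawn from
an independent family is a sum over those pairings of the factors which only
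match equal matrices. The weight of a pairing is positive and depends only on
the pairing and on $N$. When $\Tr(Y_jY_j^\ast)^N$ is expanded there are $2N$
summation indices, and a pairing of the $2N$ unprimed factors leaves at most
$K^N$ choices for them. Hence
\[
\E\Tr Y_1^{2N}\leq K^N\big(\E\Tr G^{2N}\big)^2\quad\text{and}\quad
\E\Tr(Y_2Y_2^\ast)^N\leq K^N\,\E\Tr G^{4N}.
\]
Both are at most $(CK)^N$ by Eq.~(\ref{e.gue}).
\end{proof}

\section{Crude Bounds on the Quantum Evolution}\label{sec.3}

The bounds in this section are allowed to lose powers of $N$. They correspond
to Assumption 1 and Section 6 of \cite{DT}. We start from the zero point energy
argument of \cite{Simon}.

\begin{lemma}\label{lem.simon}
As quadratic forms, $H\geq|X|/D$. Moreover $H$ has discrete spectrum and
\begin{equation}\label{e.Z}
Z\geq e^{-CN^2},\qquad \tr e^{-\beta H/2}\leq e^{CN^2\log N}.
\end{equation}
\end{lemma}

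\begin{proof}
Let $j\neq i$. For fixed $X_i$, the operator
$-\frac1{2N}\Delta_{X_j}+\frac N2|[X_i,X_j]|^2$ is a sum of oscillators whose
frequencies are the singular values of $\ad X_i$. By Eq.~(\ref{e.cas}) it is
bounded below by $\frac12\sqrt{2N}|X_i|\geq|X_i|$. So $H\geq|X_i|$, and
averaging over $i$ gives the first claim. It follows that
\[
H\geq\sum_\alpha\Big(-\frac1{4N}\partial_\alpha^2+\frac{|x_\alpha|}{2D\sqrt n}\Big).
\]
The Golden--Thompson inequality bounds the partition function of each summand
by a power of $N$. This proves the second bound in Eq.~(\ref{e.Z}) and the
discreteness of the spectrum. For the first bound, the normalized singlet
proportional to $e^{-N|X|^2/4}$ has kinetic energy $n/8$ and, by
Eq.~(\ref{e.cas}), potential energy $\binom D2(N^2-1)$.
\end{proof}

\begin{notation}[$k$-Norms]\label{not.k}
For $\psi\in\cS$ let
$\|\psi\|_k^2:=\sum_{|\mu|+|\mu'|\leq k}\|\partial^{\mu}x^{\mu'}\psi\|^2$. For an
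operator $\Psi$ on $L^2(\h^D)$ define $\|\Psi\|_k$ by the same formula, with
Hilbert--Schmidt norms on the right. An inequality between these norms for
vectors extends to operators by summing its square over an orthonormal basis.
\end{notation}

\begin{proposition}\label{pro.crude}
We have $\bigcap_k\operatorname{Dom}(H^k)=\cS$. For each $k$ there exists $r$
such that, for all $\psi\in\cS$,
\begin{equation}\label{e.scales}
\|\psi\|_k\leq N^r\|(H+1)^r\psi\|\quad\text{and}\quad
\|(H+1)^k\psi\|\leq N^r\|\psi\|_r .
\end{equation}
\end{proposition}

\begin{proof}
The second inequality follows by expanding $(H+1)^k$ into monomials. For the
other claims let $\psi\in\mathcal D:=\bigcap_k\operatorname{Dom}(H^k)$. Put
$\langle X\rangle:=(1+|X|^2)^{1/2}$ and $w:=\min(\langle X\rangle,M)^s$ with
$s\geq0$, so that $|\nabla w|\leq sw$. By Lemma \ref{lem.simon},
\[
D^{-1}\big\||X|^{1/2}w\psi\big\|^2\leq\|H^{1/2}w\psi\|^2
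=\operatorname{Re}\langle w\psi,wH\psi\rangle+\frac1{2N}\big\||\nabla w|\psi\big\|^2 .
\]
Letting $M\to\infty$ and using induction on $2s$ we find
\begin{equation}\label{e.weights}
\|\langle X\rangle^{j/2}\psi\|\leq C\|(H+1)^j\psi\|\quad\text{for all }j\in\mathbb N.
\end{equation}
Suppose that all polynomial multiples of all elements of $\mathcal D$ have $j$
derivatives in $L^2$. Since $\Delta\psi=2N^2V\psi-2NH\psi$, elliptic regularity
shows that they have $j+1$. Thus $\mathcal D=\cS$.

It remains to bound $B=\partial^\mu x^{\mu'}$ by powers of $N$ and $H+1$. We use
induction on $|\mu|$, the case $\mu=0$ being Eq.~(\ref{e.weights}). Write
$[H,B]=B_0+\sum_\alpha\partial_\alpha B_\alpha$. Here $B_0$ and $B_\alpha$ are
combinations of monomials of bounded degree with at most $|\mu|$ derivatives,
whose coefficients are bounded by a power of $N$. As $V\geq0$, an integration by
parts gives
\[
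\frac1{2N}\|\nabla B\psi\|^2\leq\langle B\psi,HB\psi\rangle
\leq\|B\psi\|\big(\|BH\psi\|+\|B_0\psi\|\big)+\|\nabla B\psi\|\sum_\alpha\|B_\alpha\psi\|.
\]
Solving for $\|\nabla B\psi\|$ completes the induction.
\end{proof}

\begin{definition}\label{def.mod}
By a \textbf{family} we mean a collection of Hilbert--Schmidt operators $\Psi$,
indexed by $N$ and possibly by further parameters in which all bounds are to be
uniform. A family is \textbf{moderate} if for each $k$ there is an $r$ with
$\|\Psi\|_k\leq N^r$. It is \textbf{negligible} if $\|\Psi\|_k=O(N^{-\infty})$
for each $k$.
\end{definition}

\begin{lemma}\label{lem.mod}
\begin{enumerate}
\item Both classes are preserved by $\{e^{-itH}\}_{t\in\R}$. They are also
preserved by differential operators of bounded order whose coefficients have
their derivatives of each order $j\geq0$ bounded by
$(N\langle X\rangle)^{r_j}$.
\item A moderate family with $\|\Psi\|_0=O(N^{-\infty})$ is negligible.
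\end{enumerate}
\end{lemma}

\begin{proof}
Item 1 follows from Eq.~(\ref{e.scales}) and the product rule. For item 2 apply
$\|B\Psi\|_0^2\leq\|\Psi\|_0\|B^\ast B\Psi\|_0$ to each monomial $B$.
\end{proof}

\section{Confinement in the Gibbs State}\label{sec.4}

In this section we prove Theorem \ref{the.conf}. The idea is to compare
successive scales. If all of the matrices have norm at most $M$, then over
Euclidean times shorter than $1/M$ each one fluctuates like a matrix Brownian
motion. These fluctuations give a mass to the other matrices. For large $M$ that
mass is enough to force their norms below $M/4$.

\subsection{The path measure}\label{sec.4.1}

By the Feynman--Kac formula, for bounded measurable $b$,
\begin{equation}\label{e.FK}
\tr\big(b\,e^{-\beta H}U(g)\big)=\int b(X(0))\,e^{-N\int_0^\beta V(X(s))ds}\,d\mathsf W_g(X).
\end{equation}
Here $\mathsf W_g$ is the unnormalized Brownian bridge measure for
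$\frac1{2N}\Delta$ from $X(0)$ to $gX(0)g^{-1}$, integrated over $X(0)$. [In this
section only, $X(s)$ denotes a path and not a Heisenberg operator.]

Add $\frac12\varepsilon^2|X|^2$ to $V$, where $0<\varepsilon\leq1$. Integrate the
measure in Eq.~(\ref{e.FK}) against $d\nu(g)$, and normalize. This defines a
probability law $\PP$ for the pair $(g,X(\cdot))$. By monotone convergence as
$\varepsilon\downarrow0$, Theorem \ref{the.conf} will follow from a bound,
uniform in $\varepsilon$, on the almost surely finite random variable
\[
\mathcal M:=\max_i\sup_{0\leq s\leq\beta}\|X_i(s)\|.
\]

\begin{lemma}\label{lem.cond}
Given $g$ and $\{X_l\}_{l\neq i}$, the path $X_i$ is centered Gaussian with
squared Cameron--Martin norm $NQ_i$, where
\[
Q_i(B):=\int_0^\beta\Big(|\dot B|^2+\varepsilon^2|B|^2+\sum_{l\neq i}\big|[X_l,B]\big|^2\Big)ds
\]
on the space of $B\in H^1([0,\beta];\h)$ with $B(\beta)=gB(0)g^{-1}$.
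\end{lemma}

\begin{proof}
Without $V$ and for fixed $g$, the $X_i$ are independent harmonic oscillator
paths with the stated boundary condition. They are centered Gaussian and
correspond to the first two terms of $Q_i$. As a function of $X_i$, $V$ is
$\frac12\sum_{l\neq i}|[X_l,X_i]|^2$ plus a constant. Now apply (G1).
\end{proof}

\begin{notation}\label{not.scales}
Let $\Theta:=\max(1,\beta^{-1})$. For an integer $K\geq4$ put
\[
M:=\Theta K^2,\qquad L:=\lceil\beta M\rceil,\qquad\ell:=\beta/L,\qquad h:=\ell/K .
\]
Since $\beta M\geq1$ we have $L\leq2\beta M$ and $\frac1{2M}\leq\ell\leq\frac1M$.
We divide $[0,\beta]$ into $L$ intervals of length $\ell$, called
\textbf{blocks}.
\end{notation}

\subsection{Generation of a mass}\label{sec.4.2}

\begin{proposition}\label{pro.mass}
There is a constant $C_1\geq1$ with the following property. Let $\mathcal A_j$
be the event that
\begin{equation}\label{e.mass}
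\int_0^\beta|B|^2ds\leq C_1KM\int_0^\beta\Big(|\dot B|^2+\big|[X_j,B]\big|^2\Big)ds
\quad\text{for all }B\in H^1([0,\beta];\h).
\end{equation}
Then $\PP(\{\mathcal M\leq M\}\setminus\mathcal A_j)\leq L(C/K)^N$.
\end{proposition}

\begin{proof}
Condition on $g$ and on paths $\{X_l\}_{l\neq j}$ whose norms never exceed $M$.
Fix a block $I$ and divide it into intervals $I_1,\dots,I_K$ of length $h$. Let
$u_k$ be $-1/h$ on the left half of $I_k$, $1/h$ on the right half, and zero
elsewhere. Set
\[
\zeta_k:=\int u_k(s)X_j(s)\,ds .
\]

We first bound the covariance of $\zeta$ from both sides. For $B\in H^1$ we have
$\int u_kB=\int w_k\dot B$, where $w_k$ is the tent function of height $1/2$ on
$I_k$. The $w_k$ have disjoint supports and $\int w_k^2\leq h$. Since
$Q_j(B)\geq\int|\dot B|^2$, (G1) shows that $\zeta$ satisfies
Eq.~(\ref{e.covup}). Next let $b\in\h$, let $s_k$ be the left endpoint of $I_k$,
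and take
\[
B(s):=-b\,1_{I_k}(s)\sin\big(2\pi(s-s_k)/h\big).
\]
This path satisfies the boundary condition for every $g$, and
$\int u_kB=2b/\pi$. Because $hM\leq1$,
\[
Q_j(B)\leq\Big(\frac{2\pi^2}h+(1+4DM^2)h\Big)|b|^2\leq\frac Ch|b|^2 .
\]
So (G1) gives $\E(\Tr b\zeta_k)^2\geq c_0h|b|^2/N$ for some $c_0>0$.

By Eq.~(\ref{e.cas}) it follows that
$\E\sum_k|[\zeta_k,b]|^2\geq2c_0Kh|b|^2$ for $b\in\h$. By Lemma \ref{lem.exp} and
Markov's inequality, $\|\mathcal L(\zeta)-\E\mathcal L(\zeta)\|\leq c_0Kh$
outside an event of probability $(C/K)^N$. When this holds, the Cauchy--Schwarz
inequality and $\int u_k^2=1/h$ yield
\begin{equation}\label{e.const}
\int_I\big|[X_j,b]\big|^2ds\geq h\sum_k\big|[\zeta_k,b]\big|^2\geq c_0h\ell|b|^2
\quad\text{for all }b\in\h.
\end{equation}

It remains to show that $\mathcal A_j$ occurs if $\mathcal M\leq M$ and
Eq.~(\ref{e.const}) holds on all $L$ blocks. Given $B\in H^1$, let $b$ be its
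mean over $I$, so that $\int_I|B-b|^2\leq\ell^2\int_I|\dot B|^2$. As
$M\ell\leq1$,
\[
\int_I\big|[X_j,b]\big|^2\leq2\int_I\big|[X_j,B]\big|^2+8\int_I|\dot B|^2 .
\]
Combining this with Eq.~(\ref{e.const}) gives
\[
\int_I|B|^2=\ell|b|^2+\int_I|B-b|^2
\leq\Big(\frac8{c_0h}+\ell^2\Big)\int_I\Big(|\dot B|^2+\big|[X_j,B]\big|^2\Big).
\]
Since $1/h\leq2KM$ and $\ell\leq1$, summing over the blocks proves
Eq.~(\ref{e.mass}).
\end{proof}

\begin{proposition}\label{pro.small}
If $i\neq j$, then
$\PP\big(\mathcal A_j\cap\{\sup_s\|X_i(s)\|>M/4\}\big)\leq L(C/K)^N$.
\end{proposition}

\begin{proof}
The event $\mathcal A_j$ depends only on $X_j$. So we may condition on $g$ and
$\{X_l\}_{l\neq i}$ and assume Eq.~(\ref{e.mass}). For every $s$ we then have
\[
|B(s)|^2\leq\frac1\beta\int|B|^2+2\Big(\int|B|^2\int|\dot B|^2\Big)^{1/2}
\leq C\Theta KM\,Q_i(B)=\frac{CM^2}KQ_i(B).
\]
For a unit vector $u$ let $\eta_s:=\langle u,X_i(s)u\rangle$. By (G1),
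\[
\E\eta_s^2\leq\frac{CM^2}{KN}\quad\text{and}\quad
\E(\eta_s-\eta_{s'})^2\leq\frac{|s-s'|}N .
\]
As $M\geq16$, (G2) shows that $|\eta_s|$ exceeds $M/8$ on a given block with
probability at most $2e^{-cKN}$. By (G3), the probability in question is at most
$2L\cdot81^Ne^{-cKN}\leq L(C/K)^N$.
\end{proof}

\subsection{Proof of Theorem \ref{the.conf}}\label{sec.4.3}

Since $D\geq2$, Propositions \ref{pro.mass} and \ref{pro.small} give
\[
\PP\big(\Theta(K/2)^2<\mathcal M\leq\Theta K^2\big)\leq C\beta\Theta K^2(C_2/K)^N
\quad\text{for all }K\geq4,
\]
with $C_2$ depending only on $D$. Choose an integer $K_0\geq\max(4,eC_2)$ and sum
over $K=2K_0,4K_0,8K_0,\dots$. For $N\geq3$ we have
$K^2(C_2/K)^N\leq C_2^3e^{3-N}/K$, and therefore
\[
\PP(\mathcal M>\Theta K_0^2)\leq C\beta\Theta e^{-N}=C\max(1,\beta)e^{-N}.
\]
This is uniform in $\varepsilon$ and proves Eq.~(\ref{e.conf}) with $R_D=K_0^2$.
The case $N=2$ is trivial once $C_D\geq e^2$. \qed

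\section{Perturbations of the Gibbs State}\label{sec.5}

From now on $R$ and $E$ are as in Theorem \ref{the.conf}. In an
out-of-time-order product the evolution acts not only on $\rho^{1/2}$ but also
on operators such as $x_\alpha(t)x_\gamma\rho^{1/2}$. We now show that these are
confined as well. The reason is that a coordinate changes the energy by much
less than $N$, so its cost in Boltzmann weight cannot offset the factor $e^{-N}$.
In the gauged model we must first allow for a few non-singlet sectors.

\begin{notation}\label{not.Pi}
In the gauged model let $\Pi_r$ be the projection onto the sum of the isotypic
components of $U$ whose types occur in the conjugation action on
$M_N(\C)^{\otimes r}$. In the ungauged model let $\Pi_r:=I$. In both cases
$\Pi_r$ commutes with $H$, $\Pi\leq\Pi_r\leq\Pi_{r+1}$, and $x_\alpha$ maps
$\Pi_r\cS$ into $\Pi_{r+1}\cS$.
\end{notation}

\begin{lemma}\label{lem.sector}
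For $r\in\mathbb N$, $Z^{-1}\tr(E\,\Pi_re^{-\beta H})\leq CN^{4r}e^{-N}$.
\end{lemma}

\begin{proof}
Only the gauged case needs an argument. There $\Pi_r=\int\varphi(g)U(g)dg$, where
$\varphi$ is the sum, over the types in question, of the dimension times the
conjugate character. These dimensions add up to at most $N^{2r}$, so
$|\varphi|\leq N^{4r}$. By Eq.~(\ref{e.FK}), $\tr(Ee^{-\beta H}U(g))\geq0$ for
all $g$. Hence $\tr(E\Pi_re^{-\beta H})\leq N^{4r}Z\tr(E\rho)$, and Theorem
\ref{the.conf} applies.
\end{proof}

\begin{definition}[Confined families]\label{def.G}
For $r\in\mathbb N$ let $\cG_r$ be the set of operators
$\Phi=Z^{-1/2}e^{-\beta H/2}A$ such that
\[
A=\Pi_r1_{H\leq rN^3}A,\qquad\|A\|\leq e^{rN^{3/4}},\qquad\|\Phi\|_0\leq N^r .
\]
A family is \textbf{confined} if, for some fixed $r$, it differs by a negligible
family from one contained in $\cG_r$.
\end{definition}

The set $\cG_r$ is invariant under left multiplication by $e^{-itH}$ and by
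$H/(rN^3)$. A linear combination of its elements, with coefficients whose
absolute sum is bounded by a power of $N$, lies in some $\cG_{r'}$.

\begin{lemma}\label{lem.G}
A confined family is moderate and satisfies $\|E\Psi\|_0=O(N^{-\infty})$.
Moreover, $\rho^{1/2}$ is confined.
\end{lemma}

\begin{proof}
The set $\cG_r$ is moderate by Eq.~(\ref{e.scales}). For $\Phi\in\cG_r$, Lemma
\ref{lem.sector} gives
\[
\|E\Phi\|_0\leq CN^{2r}\exp\big(rN^{3/4}-N/2\big)=O(N^{-\infty}).
\]
Next, $1_{H\leq N^3}\rho^{1/2}\in\cG_1$, while
\[
\big\|(H+1)^k1_{H>N^3}\rho^{1/2}\big\|_0^2\leq Ce^{-\beta N^3/4}Z^{-1}\tr e^{-\beta H/2}.
\]
The right side is $O(N^{-\infty})$ by Eq.~(\ref{e.Z}). So this remainder is
negligible by Eq.~(\ref{e.scales}).
\end{proof}

Give $X_i$ the \textbf{weight} one and $P_i$ the weight two. By
Eq.~(\ref{e.eom}), $i[H,\cdot\,]$ sends a product of these matrices of total
weight $d$ to a combination of products of weight $d+1$, with coefficients
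independent of $N$.

\begin{lemma}\label{lem.weight}
If $Y$ is a product of the matrices $X_i$ and $P_i$ of total weight $d$, then
\[
\|Y(u\otimes\Phi)\|_{HS}\leq C(d,r)N^{r+d/2}
\]
for all $\Phi\in\cG_r$ and all unit vectors $u\in\C^N$.
\end{lemma}

\begin{proof}
We suppress $u$ and use induction on $d$, the case $d=0$ being clear.

Suppose that $Y=X_iY'$. Let $\chi$ be the convolution of the indicator function
of $\{\max_i\|X_i\|>R+\frac12\}$ with a product mollifier supported in the cube
$|x_\alpha|\leq1/(4\sqrt n)$. Then $0\leq\chi\leq E$, the derivatives of $\chi$
are bounded by powers of $N$, and $\chi=1$ on the open set
$\{\max_i\|X_i\|>R+1\}$. By Lemmas \ref{lem.mod} and \ref{lem.G}, $\chi\Phi$ is
negligible. Since $Y$ is a differential operator, $Y\Phi=Y\chi\Phi$ on that open
set. Therefore
\[
\|Y\Phi\|_{HS}\leq(R+1)\|Y'\Phi\|_{HS}+O(N^{-\infty}).
\]

Suppose instead that $Y=P_iY'$. The Fourier transform shows that
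$P_i^2\leq N^{-1}\sum_\alpha p_\alpha^2\leq2H/N$ as forms on $\C^N\otimes\cS$.
Hence
\[
\|Y\Phi\|_{HS}^2\leq\frac2N\|Y'\Phi\|_{HS}\big(\|Y'H\Phi\|_{HS}+\|[H,Y']\Phi\|_{HS}\big).
\]
Here $Y'$ has weight $d-2$, $[H,Y']$ has weight $d-1$, and
$H\Phi\in rN^3\cG_r$. By induction the right side is at most
\[
CN^{-1}N^{r+d/2-1}\big(N^3N^{r+d/2-1}+N^{r+(d-1)/2}\big)\leq CN^{2r+d}.\qedhere
\]
\end{proof}

\begin{theorem}\label{the.stable}
The class of confined families is preserved by $\{e^{-itH}\}_{t\in\R}$. It is
also preserved by multiplication by polynomials in the $x_\alpha$ of bounded
degree whose coefficients are bounded by a power of $N$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem.mod} and the comments after Definition \ref{def.G}, it is
enough to show that $\{x\Phi\}$ is confined, where $x=x_\alpha$ and
$\Phi\in\cG_r$. Let $\Lambda:=N^{3/4}$. Choose a Schwartz function $\phi$ such
that $\hat\phi(\xi):=\int\phi(s)e^{is\xi}ds$ is supported in $[-1,1]$ and equals
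one near zero. On $\cS$ define
\[
x^\flat:=\int\phi(s)\,x(s/\Lambda)\,ds .
\]

We claim that $x^\flat\Phi\in\cG_{r'}$ for a suitable $r'$. Between eigenvectors
of $H$ with eigenvalues $\epsilon_1$ and $\epsilon_2$, the matrix element of
$x^\flat$ is that of $x$ multiplied by
$\hat\phi((\epsilon_1-\epsilon_2)/\Lambda)$. Consequently
\[
x^\flat\Phi=Z^{-1/2}e^{-\beta H/2}x^\sharp A,
\]
where $x^\sharp$ is defined like $x^\flat$, using the function $\phi^\sharp$
whose Fourier transform is $\hat\phi(\xi)e^{\beta\Lambda\xi/2}$. That transform
and its first two derivatives are $O(e^{\beta\Lambda})$, so
$\|\phi^\sharp\|_{L^1}\leq Ce^{\beta\Lambda}$. The operator $x^\sharp$ raises the
energy by at most $\Lambda$ and maps $\Pi_r\cS$ into $\Pi_{r+1}\cS$. Finally,
$\|x1_{H\leq rN^3}\|$ is bounded by a power of $N$, by Eq.~(\ref{e.scales}). Thus
$\|x^\sharp A\|\leq e^{r'N^{3/4}}$ and $\|x^\flat\Phi\|_0\leq N^{r'}$ for large
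$r'$, which proves the claim.

It remains to show that the moderate family $(x-x^\flat)\Phi$ is negligible. The
function $\phi$ has integral one and all of its higher moments vanish. So by
Taylor's formula, for each $k\geq1$,
\[
\|(x-x^\flat)\Phi\|_0\leq C\Lambda^{-k}\sup_s\big\|x^{(k)}e^{-isH}\Phi\big\|_0,
\]
where $x^{(k)}$ results from applying $i[H,\cdot\,]$ to $x$ $k$ times. We have
$x^{(k)}=\Tr(e_aY)$, where $Y$ is a fixed combination of products of weight
$k+1$. Lemma \ref{lem.weight} now gives
\[
\|(x-x^\flat)\Phi\|_0\leq CN^{-3k/4}N^{1+r+(k+1)/2}=CN^{r+3/2-k/4}.
\]
As $k$ is arbitrary, item 2 of Lemma \ref{lem.mod} finishes the proof.
\end{proof}

\section{Truncated Evolutions}\label{sec.6}

Fix a real $f\in C_c^\infty(\R)$ with $f(y)=y$ for $|y|\leq1$, and let
$f_R(y):=Rf(y/R)$. Note that
$V=\sum_{i<j}\Tr(X_i^2X_j^2-X_iX_jX_iX_j)$ is a sum of traces of words.

\begin{definition}[Truncation]\label{def.trunc}
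For a word $W$ let $\tilde W(X):=W(f_R(X_1),\dots,f_R(X_D))$, and define
$\tilde V$ in the same way. The \textbf{truncated Hamiltonian} and
\textbf{truncated evolution} are
\[
\tilde H:=-\frac1{2N}\Delta+N\tilde V\quad\text{and}\quad
B^t:=e^{it\tilde H}Be^{-it\tilde H}.
\]
\end{definition}

We have $\tilde W=W$ and $\tilde V=V$ wherever $E=0$. The potential $\tilde V$
is smooth, and it is bounded together with all of its derivatives. So
$e^{-it\tilde H}$ preserves $\cS$ (see \cite{Hunziker}), and the computations
below are valid on $\C^N\otimes\cS$. In this section $\|\cdot\|$ is the operator
norm on $\C^N\otimes L^2(\h^D)$.

\subsection{Smooth words}\label{sec.6.1}

\begin{definition}\label{def.smooth}
A \textbf{smooth word} $F$ is a finite sum of functions of the form
\begin{equation}\label{e.smooth}
X\mapsto\int_{\R^m}A_0e^{i\xi_1X_{i_1}}A_1\cdots e^{i\xi_mX_{i_m}}A_m\,d\mu(\xi),
\qquad\|A_j\|\leq1,
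\end{equation}
and of traceless parts of such functions. Here $\mu$ is a complex measure with
finite moments. For a given representation of $F$, let $\langle F\rangle_k$ be
the sum over its terms of $\int|\xi|_1^k\,d|\mu|(\xi)$, where
$|\xi|_1:=\sum_j|\xi_j|$.
\end{definition}

\begin{lemma}\label{lem.smooth}
If $W$ is a word of length $m$, then $\tilde W$ and $\nabla_i\Tr\tilde W$ are
smooth words with
\[
\langle\tilde W\rangle_k\leq C(k,m)R^{m-k}\quad\text{and}\quad
\langle\nabla_i\Tr\tilde W\rangle_k\leq C(k,m)R^{m-k-1}.
\]
These constants do not depend on $\beta$.
\end{lemma}

\begin{proof}
The first bound follows from Fourier inversion for $f$. For the second,
differentiate the trace of Eq.~(\ref{e.smooth}) with respect to $X_i$ in the
direction $B\in\h$. This replaces one factor $e^{i\xi_jX_i}$ at a time by
\begin{equation}\label{e.duh}
i\xi_j\int_0^1e^{is\xi_jX_i}Be^{i(1-s)\xi_jX_i}\,ds .
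\end{equation}
By cyclicity of the trace the result is $\Tr(BG)$, where $G$ is a smooth word.
The value of $|\xi|_1$ is unchanged and the total weight has been multiplied by
at most $|\xi|_1$. So $\langle G\rangle_k\leq\langle\tilde W\rangle_{k+1}$, and
the gradient is the traceless part of $G$.
\end{proof}

In particular we may fix $v_0=C(D)R\geq1$ such that
\begin{equation}\label{e.v0}
2\langle\nabla_i\tilde V\rangle_1\leq v_0^2\quad\text{for all }i .
\end{equation}

\subsection{Commutator estimates}\label{sec.6.2}

\begin{notation}\label{not.delta}
With words and times as in Theorem \ref{the.main}, let
$\delta_jY:=[Y,(\Tr\tilde W_j)^{t_j}]$ for $1\leq j\leq k$. For
$S\subset\{1,\dots,k\}$ let $\delta_S$ be the composition of the $\delta_j$ with
$j\in S$, the smallest index acting first. For $S\neq\emptyset$ put
\[
y_S(t):=\max_i\|\delta_SX_i^t\| .
\]
\end{notation}

Let $j:=\min S$. Heisenberg's equations for $\tilde H$, integrated from $t_j$,
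read
\[
X_i^t=X_i^{t_j}+(t-t_j)P_i^{t_j}-\int_{t_j}^t(t-s)(\nabla_i\tilde V)^s\,ds .
\]
Since $\delta_jX_i^{t_j}=0$, Eq.~(\ref{e.Pb}) implies
\begin{equation}\label{e.var}
\delta_SX_i^t=-\frac{i(t-t_j)}N\,\delta_{S\setminus\{j\}}(\nabla_i\Tr\tilde W_j)^{t_j}
-\int_{t_j}^t(t-s)\,\delta_S(\nabla_i\tilde V)^s\,ds .
\end{equation}
Only bounded operators appear on the right, so $y_S$ is locally bounded.

\begin{lemma}[Chain rule]\label{lem.chain}
If $F$ is a smooth word, then
\[
\|\delta_SF^t\|\leq2\sum_{\mathcal P}\langle F\rangle_{|\mathcal P|}\prod_{J\in\mathcal P}y_J(t),
\]
where $\mathcal P$ runs over the partitions of $S$. [For $S=\emptyset$ the right
side is $2\langle F\rangle_0$.]
\end{lemma}

\begin{proof}
Each $\delta_j$ is a derivation which annihilates constant matrices. It acts on
an exponential of $X_i^t$ by Eq.~(\ref{e.duh}) with $B=\delta_jX_i^t$. View the
integrand in Eq.~(\ref{e.smooth}) as an ordered product along an interval of
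length $|\xi|_1$, and apply the derivations in turn. Each one either acts on a
factor inserted earlier, or inserts a new factor at a point which is integrated
over the interval. We therefore obtain one integral for each partition
$\mathcal P$, over a cube of volume $|\xi|_1^{|\mathcal P|}$. Its integrand is a
product of contractions and of one factor $\delta_JX_i^t$ for each
$J\in\mathcal P$. Finally, the map $Y\mapsto Y-I\otimes N^{-1}\Tr Y$ commutes with
each $\delta_j$ and has norm at most two.
\end{proof}

\begin{theorem}\label{the.trunc}
In the setting of Theorem \ref{the.main},
\[
\big\|\delta_{\{1,\dots,k\}}\tilde W_0^{t_0}\big\|\leq C\big(e^{2v_0\tau}/N\big)^k .
\]
\end{theorem}

\begin{proof}
Let $\Gamma:=(1+\tau)e^{v_0\tau}\leq e^{2v_0\tau}$. We show by induction on $|S|$
that, for $t$ in the given time interval and $j=\min S$,
\begin{equation}\label{e.ind}
y_S(t)\leq C\,a_S\,e^{v_0|t-t_j|},\quad\text{where}\quad a_S:=N^{-|S|}\Gamma^{|S|-1}.
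\end{equation}
Observe that Eq.~(\ref{e.ind}) for a set $J$ implies
\begin{equation}\label{e.ind2}
y_J(t)\leq C(\Gamma/N)^{|J|}/(1+\tau).
\end{equation}

Assume these bounds for all non-empty proper subsets of $S$. By Lemma
\ref{lem.chain}, the first term on the right of Eq.~(\ref{e.var}) has norm at
most $Ca_S|t-t_j|$. In the integrand of the second term, the partition with one
block contributes at most $v_0^2y_S(s)$, by Eq.~(\ref{e.v0}). For any other
partition we use Eq.~(\ref{e.ind}) on the block containing $j$ and
Eq.~(\ref{e.ind2}) on the remaining blocks. Thus, for $t\geq t_j$,
\[
y_S(t)\leq Ca_S(t-t_j)+\int_{t_j}^t(t-s)\Big(v_0^2y_S(s)+\frac{Ca_S}{1+\tau}e^{v_0(s-t_j)}\Big)ds .
\]
Iterating this inequality gives
\[
y_S(t)\leq Ca_S\frac{\sinh v_0(t-t_j)}{v_0}
+\frac{Ca_S}{1+\tau}\int_{t_j}^t\frac{\sinh v_0(t-s)}{v_0}\,e^{v_0(s-t_j)}ds,
\]
which implies Eq.~(\ref{e.ind}) because $t-t_j\leq\tau$. The case $t\leq t_j$ is
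the same. The theorem now follows from Eq.~(\ref{e.ind2}) and Lemma
\ref{lem.chain} applied to $\tilde W_0$.
\end{proof}

\section{Asymptotics of the Truncated Evolutions}\label{sec.7}

\begin{theorem}\label{the.compare}
Let each of $O_0,\dots,O_k$ be either an entry or the trace of a word of length
at most $m$, and let $\tilde O_j$ be its truncation. Then, uniformly for
$|t_0|,\dots,|t_k|\leq N$,
\begin{equation}\label{e.compare}
\big\|O_0(t_0)\cdots O_k(t_k)-\tilde O_0^{t_0}\cdots\tilde O_k^{t_k}\big\|_\rho=O(N^{-\infty}).
\end{equation}
\end{theorem}

\begin{proof}
Let $\Psi$ be a confined family. If a function $b$ satisfies
$|b|\leq(N\langle X\rangle)^rE$, then by Lemma \ref{lem.G} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{e.cs}
\|b\Psi\|_0^2\leq\|E\Psi\|_0\,\big\|(N\langle X\rangle)^{2r}\Psi\big\|_0=O(N^{-\infty}).
\end{equation}
This applies to $b=O_j-\tilde O_j$ and to $b=N(V-\tilde V)$. The family
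$\{e^{-isH}\Psi\}_{s\in\R}$ is confined by Theorem \ref{the.stable}. Hence
Duhamel's formula gives, for $|t|\leq N$,
\begin{equation}\label{e.prop}
\big\|(e^{-itH}-e^{-it\tilde H})\Psi\big\|_0
\leq|t|\sup_s\big\|N(V-\tilde V)e^{-isH}\Psi\big\|_0=O(N^{-\infty}).
\end{equation}

Now write the first product in Eq.~(\ref{e.compare}) as $B_1\cdots B_{3k+3}$,
where each $B_l$ is one of the operators $O_j$ or $e^{\pm it_jH}$. Let
$\tilde B_l$ be its truncated counterpart. We must estimate
\[
\sum_l\tilde B_1\cdots\tilde B_{l-1}(B_l-\tilde B_l)\Psi_l,\quad\text{where}\quad
\Psi_l:=B_{l+1}\cdots B_{3k+3}\,\rho^{1/2}.
\]
Each $\Psi_l$ is confined, by Lemma \ref{lem.G} and Theorem \ref{the.stable}. So
$\|(B_l-\tilde B_l)\Psi_l\|_0=O(N^{-\infty})$ by Eqs.~(\ref{e.cs}) and
(\ref{e.prop}). Each of the remaining factors has operator norm at most $CN$.
\end{proof}

\section{Proof of the main Theorems}\label{sec.8}

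\subsection{Proof of Theorem \ref{the.main}}

Let $v:=2v_0$, which has the form (\ref{e.v}). Since $\rho$ commutes with $H$, we
may translate the times into $[0,\tau]$. Each entry of the iterated commutator
in Eq.~(\ref{e.main}) is a signed sum of $2^k$ products of the kind considered in
Theorem \ref{the.compare}.

If $\tau\leq N$, Theorems \ref{the.compare} and \ref{the.trunc} bound the left
side of Eq.~(\ref{e.main}) by
\[
\big\|\delta_{\{1,\dots,k\}}\tilde W_0^{t_0}\big\|+O(N^{-\infty})\leq C(e^{v\tau}/N)^k .
\]
If $\tau>N$, we use only that these products applied to $\rho^{1/2}$ form a
moderate family, uniformly in the times. The left side of Eq.~(\ref{e.main}) is
then at most $N^r\leq C(e^{vN}/N)^k$. \qed

\subsection{Proof of Corollary \ref{cor.size}}

By Eq.~(\ref{e.eom}) and Taylor's formula,
\[
P_i(t)=X_i(t+1)-X_i(t)+\int_0^1(1-s)(\nabla_iV)(t+s)\,ds .
\]
This expresses $P_i(t)$ through words of length at most three at times in
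$[t,t+1]$. Let $Y$ and $Y'$ each be one of the $2D$ matrices $X_i,P_i$. Theorem
\ref{the.main} with $k=1$ then gives, for every constant matrix $A$,
\[
\big\|[Y(t),\Tr(AY')]\big\|_\rho^2\leq C\|A\|^2N^{-2}e^{2v|t|}.
\]
Write $Y=N^{-1/2}\sum_ae_a\otimes z_a$ and $Y'=N^{-1/2}\sum_be_b\otimes z_b'$, and
take $A=G$ to be a GUE matrix. The variables $\Tr(Ge_b)$ are independent and
centered with variance $1/N$, and $\E\|G\|^2\leq C$ by Eq.~(\ref{e.gue}). Taking
expectations yields
\[
N^{-4}\sum_{a,b}\big\|[z_a(t),z_b']\big\|_\rho^2\leq CN^{-2}e^{2v|t|}.
\]
Summing over $Y$ and $Y'$ proves Eq.~(\ref{e.size}). \qed

\subsection{Proof of Corollary \ref{cor.fast}}

Where $E=0$ we have $|X|^2\leq DNR^2$ and $V\leq CNR^4$. By Eq.~(\ref{e.cs}) the
set where $E=1$ contributes $O(N^{-\infty})$ to the thermal means of these
functions. Hence $\sigma^2\leq C$ and $\tr(V\rho)\leq CN$. The virial theorem,
applied to each eigenfunction of $H$, gives
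\[
\sum_\alpha\|p_\alpha\|_\rho^2=4N\tr(V\rho)\leq Cn .
\]
Since $\|q_\alpha\|_\rho\|p_\alpha\|_\rho\geq1/2$ for each $\alpha$, the
Cauchy--Schwarz inequality shows that $\sigma^2\geq c$. The bound on
$\mathcal C(t)$ is contained in Eq.~(\ref{e.size}), and Eq.~(\ref{e.fast})
follows.

For the last assertion note that $\psi\in\cS$ almost surely, because
$\E\|H^k\psi\|^2<\infty$ for all $k$. Let
$F(t):=n^{-1}([q_\alpha(t),q_\gamma]\psi)_{\alpha,\gamma}$, so that
$\mathcal C_\psi=\|F\|^2$ and $F(0)=0$. Since $\dot q_\alpha=p_\alpha$,
Eq.~(\ref{e.size}) gives
$\E(\|F(s)\|^2+\|\dot F(s)\|^2)\leq Cn^{-1}e^{2v|s|}$. Therefore
\[
\E\sup_te^{-3v|t|}\mathcal C_\psi(t)
\leq\int_\R e^{-3v|s|}\,\E\big(\|F(s)\|^2+\|\dot F(s)\|^2\big)ds\leq\frac Cn,
\]
and Markov's inequality proves Eq.~(\ref{e.pure}). \qed

\subsection{Proof of Corollary \ref{cor.trace}}

For any matrix $Y$ of operators,
$\|\Tr Y\|_\rho\leq\sum_c\|Y_{cc}\|_\rho\leq N\|Y\|_\rho$. Apply this to the
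iterated commutator in Eq.~(\ref{e.main}). \qed

\section{Appendix: The scrambling bound in terms of the 't Hooft coupling}\label{sec.9}

Let $\mathsf q_i:=\sum_ae_aq_{ia}$ and $\mathsf p_i:=\sum_ae_ap_{ia}$. In the
physics literature the model is usually written as
\[
H_\lambda=\Tr\Big(\frac12\sum_i\mathsf p_i^2
-\frac{g_{YM}^2}4\sum_{i,j}[\mathsf q_i,\mathsf q_j]^2\Big),
\qquad\lambda:=g_{YM}^2N ,
\]
so that $H_1=H$.

\begin{corollary}\label{cor.units}
Fix $\lambda,\beta,\theta>0$, and define $t_\ast(\theta)$ as in Definition
\ref{def.t} using $H_\lambda$ and its gauged or ungauged Gibbs state. Then
\[
\liminf_{N\to\infty}\frac{t_\ast(\theta)}{\log n}\geq\frac1{2\kappa}\min\big(\beta,\lambda^{-1/3}\big),
\]
with $\kappa=\kappa(D)$ as in Theorem \ref{the.main}. In particular
Eq.~(\ref{e.conj}) holds for large $N$ at every temperature. For
$\beta^{-1}\geq\lambda^{1/3}$ its constant may be chosen independently of
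$\beta$ and $\lambda$.
\end{corollary}

\begin{proof}
The unitary dilation which sends $(q,p)$ to $(\lambda^{-1/6}q,\lambda^{1/6}p)$
commutes with $\Pi$ and transforms $H_\lambda$ into $\lambda^{1/3}H$. The powers
of $\lambda$ cancel in the ratio $\mathcal C/\sigma^4$. So the claim is
Eq.~(\ref{e.fast}) with $\beta$ and $t$ replaced by $\lambda^{1/3}\beta$ and
$\lambda^{1/3}t$.
\end{proof}

\end{document}
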